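\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{df}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\A{\mathsf{A}}
\def\se{\mathsf{e}}
\def\sj{\mathsf{j}}
\def\ld{\mathsf{s}}
\def\bb{\mathsf{b}}
\def\cc{\mathsf{c}}
\def\1{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Spin diffusion in the XXZ chain]{Diffusive limit for spin transport\\in the easy-axis XXZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that spin transport in the quantum XXZ chain is diffusive at infinite temperature, for every anisotropy $\Delta>1$. The rescaled spin correlation function converges weakly to a heat kernel, the Green--Kubo integral converges in the Ces\`aro sense, and both give the diffusion constant predicted by generalized hydrodynamics. The magnetization transferred across a bond is of order $t^{1/4}$, with a non-Gaussian limit law. The proof rests on an operator-valued version of the effective distances that linearise the box-ball system. On the effective scale of large solitons the magnetization profile is frozen, and diffusion is produced by the fluctuations of the change of scale.
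\end{abstract}

\maketitle

\section{Introduction}

The XXZ chain is the standard example of an interacting integrable quantum system. Simulations and physical arguments indicate that, in its easy-axis regime $\Delta>1$, spin spreads diffusively at zero magnetization, even though the quasi-particles move ballistically; see the survey \cite{Rev}. The box-ball system (BBS) is the crystal limit of the vertex models behind this chain \cite{IKT}. Croydon and Sasada \cite{CS}, building on \cite{FNRW}, derived its generalized hydrodynamic limit by passing to `effective distances', in which solitons of bounded size move freely. Here we construct effective distances for the quantum chain, and follow them as the soliton size diverges. This takes us past the Euler scale, to a proof of spin diffusion with the exact diffusion constant.

The model has a spin $(S^1_x,S^2_x,S^3_x)$ of size $1/2$ at each $x\in\Z$, and Hamiltonian
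\[H=\sum_xh_x,\qquad h_x:=S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta S^3_xS^3_{x+1},\qquad\Delta=\cosh\eta,\quad\eta>0.\]
We write $\tau_t(a)=a(t)$ for the Heisenberg evolution, $\theta_x$ for translation, and $\tr$ for any normalized trace. On the spin algebra, $\tr$ is the infinite-temperature state, and we set $\|a\|_n:=(\tr|a|^n)^{1/n}$. With $S_x:=S^3_x$, the current $I_x:=i[h_x,S_{x+1}]$ satisfies $\dot S_x=I_{x-1}-I_x$. Our results concern
\[\mathcal{C}(x,t):=\tr\left(S_x(t)S_0\right),\qquad J(x,t):=\int_0^tI_x(s)\,ds.\]
The transfer of magnetization can also be defined by measuring $Q=\sum_{0<x\leq m}S_x$ at times $0$ and $t$ in the chain on $[-m,m]$, subtracting the outcomes, and letting $m\to\infty$. We call the resulting random variable $\mathcal{J}_t$.

Generalized hydrodynamics (GHD) describes the chain through solitons, or strings, of size $k\geq1$ and rapidity $\mu$. At infinite temperature their density of available states and effective speed are, in our normalization,
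\begin{equation}\label{speed}
\rho_k:=(k+1)\left(\frac{a_k}{k}-\frac{a_{k+2}}{k+2}\right),\qquad v_k^{\mathrm{eff}}:=\beta\frac{\rho_k'}{\rho_k},
\end{equation}
where $a_k(\mu):=\sinh k\eta/(\cosh k\eta-\cos2\mu)$ and $\beta:=\frac12\sinh\eta$. The diffusion constant predicted from these data in \cite{GV} (see also \cite{DBD}) is
\begin{equation}\label{D}
D:=\frac{2\sinh\eta}{9\pi}\sum_{k\geq1}(k+1)\left(\frac{k+2}{\sinh k\eta}-\frac{k}{\sinh(k+2)\eta}\right)\in(0,\infty).
\end{equation}

\begin{thm}\label{main}
Let $\Delta>1$. Let $\mathcal{Z}$ and $\mathcal{N}$ be independent centred Gaussian variables with variances $2D$ and $1$. The following hold as $t\to\infty$.\\
(a) For every $F\in C^2_c(\R)$,
\[\sum_xF\left(\frac{x}{\sqrt t}\right)\mathcal{C}(x,t)\to\frac14\int_\R F(u)\frac{e^{-u^2/4D}}{\sqrt{4\pi D}}\,du.\]
(b) The Green--Kubo formula holds:
\[\int_0^t\left(1-\frac st\right)\sum_x\tr\left(I_x(s)I_0\right)ds\to\frac D4.\]
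(c) The spectral distribution of $t^{-1/4}J(0,t)$ converges, with all moments, to the law of $\frac12|\mathcal{Z}|^{1/2}\mathcal{N}$. In particular, $\tr J(0,t)^2\sim\frac12\sqrt{Dt/\pi}$. The variables $t^{-1/4}\mathcal{J}_t$ have the same limit in distribution.
\end{thm}

\begin{rem}
(a) The factor $1/4$ is the susceptibility $\tr S_0^2$. Part (b) implies that the spin Drude weight vanishes.\\
(b) The proof uses neither Bethe eigenstates nor the string hypothesis, and does not assume that the known conserved charges are complete.\\
(c) We use throughout that the state is a trace. Finite temperatures, a local limit theorem for $\mathcal{C}$, and the point $\Delta=1$ are not treated.
\end{rem}

We derive Theorem \ref{main} from two further results. The first describes the mechanism: on the diffusive scale, the profile at time $t$ is a translate of the initial one, by an amount that depends only on distant spins.

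\begin{thm}\label{frozen}
There exist $D_*\geq0$ and self-adjoint local operators $Y_t=Y^-_t+Y^+_t$ with the following properties. The operator $Y^\pm_t$ is supported in $\{\pm x>t^{3/4}\}$ and commutes with the total magnetization. The moments of $Y_t/\sqrt t$ converge to those of a centred Gaussian variable with variance $2D_*$. For all $n,K<\infty$, uniformly in $|x_0|\leq K\sqrt t$,
\[\Big\|J(x_0,t)-\sum_{|x|\leq t^{3/4}}S_x\left(\1_{\{x+Y_t>x_0\}}-\1_{\{x>x_0\}}\right)\Big\|_n=o(t^{1/4}).\]
\end{thm}

The second expresses the variance of the translation as a weighted flux of solitons. An overline denotes the average over $\mu\in[0,2\pi]$.

\begin{thm}\label{value}
It holds that $D_*=\frac19\sum_{k\geq1}k(k+2)\,\overline{|v_k^{\mathrm{eff}}|\rho_k}=D$.
\end{thm}

We next recall the background. GHD was proposed in \cite{BCDF,CDY}. Besides the BBS, it has been proved for hard rods and, recently, for the Toda lattice at small density \cite{AN2}, whose equilibrium fluctuations are treated in \cite{AN1}. For the XXZ chain, the picture of large magnetic domains displaced by small solitons is due to Gopalakrishnan and Vasseur \cite{GV}, and the law in Theorem \ref{main}(c) was predicted in \cite{GMVK}; see \cite{YKBI} for a hydrodynamic derivation. Diffusion and this law were obtained exactly for a classical automaton in \cite{MKlP,KSPIP}. Exact results on anomalous current fluctuations in quantum dynamics appear in \cite{FIKYS} and, for the strong-anisotropy limit of the XXZ chain, in \cite{IKFS}. At finite $\Delta>1$, lower bounds on the diffusion constant are given in \cite{P,MKP,D1}. We are not aware of an earlier proof that it is finite.

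Several of our tools have precedents. The charges we use are versions of the quasi-local charges of \cite{IMP}, and the combinations appearing in Section \ref{speedsec} are those of the string-charge duality \cite{IQDB}. Effective speeds were identified in the currents of finite-volume eigenstates in \cite{BPP}. Section \ref{eulersec} is a form of the hydrodynamic projection principle of \cite{D2}. Lemma \ref{forget} is an instance of asymptotic completeness in the sense of \cite{KM}, and its proof uses the relaxation idea of \cite{BG}. The main new ingredients are the conservation law of Lemma \ref{cons}, the comparison of effective distances in Proposition \ref{compare}, and the degeneration argument of Section \ref{speedsec}.

Section \ref{carsec} constructs the effective distances, and Section \ref{eulersec} describes Euler-scale fluctuations. Theorems \ref{frozen}, \ref{value} and \ref{main} are proved in Sections \ref{diffsec}, \ref{speedsec} and \ref{gksec}, respectively. Constants $C,c>0$ may depend on $\eta$ and on the index of the norm in use.

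\section{Quantum carrier and dynamics}\label{carsec}

\subsection{Carriers}

Let $q:=e^{-\eta}$. For $k\geq0$, put $r:=(k+1)/2$, and equip $V_k:=\C^{k+1}$ with a load operator $\ld$ having eigenvalues $-k/2,\dots,k/2$. The Lax operator $L^{(k)}(u)$ acts on $V_k\otimes\C^2$ and commutes with $\ld+S$. On the eigenspace $\ld+S=y$ it equals $e^u$ if $|y|=r$. Otherwise, in the basis $(\uparrow,\downarrow)$, it equals
\begin{equation}\label{lax}
\frac{e^u}{\sinh(u+\eta r)}\begin{pmatrix}\sinh(u+\eta y)&\chi_y\\ \chi_y&\sinh(u-\eta y)\end{pmatrix},\qquad\chi_y:=\sqrt{\sinh^2\eta r-\sinh^2\eta y}.
\end{equation}
It is unitary for imaginary $u$, and invariant under the flip $(\ld,S)\mapsto(-\ld,-S)$. For $u=0$ and $q\to0$, it is the local rule of the BBS carrier with capacity $k$. In a product $L^{(k)}L^{(l)}$, the factors act on different carrier spaces and on the same spin. We quote three standard facts; see \cite{Jimbo,KR} and \cite[Sections 4 and 5]{CP}.

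\begin{itemize}
\item[(F1)] Each $L^{(k)}$ satisfies the Yang--Baxter relation with the six-vertex matrix on two spins, and hence so does every product of them.
\item[(F2)] There are operators $R_{kl}(u)$ on $V_k\otimes V_l$, holomorphic for $\mathrm{Re}\,u>-\eta$, which preserve the total load, fix the vector of maximal load, and satisfy
\[R_{kl}(u_1-u_2)L^{(k)}(u_1)L^{(l)}(u_2)=L^{(l)}(u_2)L^{(k)}(u_1)R_{kl}(u_1-u_2).\]
The operator $R_{kk}(0)$ is the transposition $\mathsf{P}$. Up to a nonzero constant,
\[\det R_{kl}(u)=\prod_{1\leq m\leq n\leq k\wedge l}\left(\frac{\sinh(\eta(\frac{k+l}2+1-m)-u)}{\sinh(\eta(\frac{k+l}2+1-m)+u)}\right)^{k+l+1-2n}.\]
\item[(F3)] For $k\geq1$, the kernel of $R_{kk}(\eta)$ is a line, on which the product $L^{(k)}(u+\frac\eta2)L^{(k)}(u-\frac\eta2)$ acts as a scalar. The action on the quotient is $L^{(k+1)}(u)L^{(k-1)}(u)$, up to a similarity independent of $u$.
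\end{itemize}

\begin{df}
A \emph{carrier} is a function
\[L(\mu)=\Xi\,L^{(k_1)}(i\mu+u_1)\cdots L^{(k_m)}(i\mu+u_m)\,\Xi^{-1}\]
that is unitary for all real $\mu$. Here $|\mathrm{Re}\,u_j|<\eta/2$, and $\Xi$ is an invertible operator on $V=\bigotimes_jV_{k_j}$ preserving the total load. We call $L^{(k)}(i\mu)$ the carrier of capacity $k$.
\end{df}

We write $L_x$ for $L$ acting on spin $x$, and a prime for $\partial_\mu$. Differentiating (F1) at equal rapidities gives Sutherland's identity
\begin{equation}\label{suth}
i[h_x,L_{x+1}L_x]=\beta\left(L_{x+1}L_x'-L_{x+1}'L_x\right).
\end{equation}

\subsection{Starting the carrier at $-\infty$}

Let $\mathcal{M}_B$ be the von Neumann algebra of the spins in $B\subseteq\Z$ in the tracial representation, and $\E_x$ the conditional expectation onto $\mathcal{M}_{\leq x}$. Fix a carrier and a real $\mu$, and set $T_x:=L_xL_{x-1}\cdots L_{-N+1}$.

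\begin{lem}\label{forget}
(a) For $a\in\End V$, the operators $T_x^{-1}aT_x$ converge in $L^2$, exponentially fast as $N\to\infty$, to some $\iota_x(a)\in\mathcal{M}_{\leq x}$.\\
(b) Only scalar elements of $\End V$ commute with $L(\mu)$.\\
(c) The partial traces $\tr_V(T_x^{-1}aT_x)$ converge exponentially fast, uniformly as $L(\mu)$ is replaced by any sufficiently close matrix.
\end{lem}
\begin{proof}
Let $\Omega$ be the unit vector of maximal load. The block $L_{\uparrow\uparrow}$ preserves the load. It is similar to a triangular matrix whose diagonal entries are products of numbers
\[e^u\sinh(u+\eta(r-n))/\sinh(u+\eta r),\qquad0\leq n\leq k,\]
one for each factor. For $\mathrm{Re}\,u>-\eta/2$, the modulus is strictly largest at $n=0$. Hence $L_{\uparrow\uparrow}$ has spectral radius less than one on $\Omega^\perp$. Since $L_{\downarrow\uparrow}$ raises the load, a carrier fed with up spins relaxes to $\Omega$, and the same is true for $L^*$. So, if $\Uparrow$ is the all-up state and $v\in V$, both $T_x(v\otimes{\Uparrow})$ and $T_x^*(v\otimes{\Uparrow})$ are within $o(1)$ of vectors of the form $\Omega\otimes\xi$.

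Let $\mathcal{S}$ be the space of traceless $a$ with $\tr_V(T_x^*aT_x)=0$ for all $N$. If $a\in\mathcal{S}$, then every matrix element of $T_x^*aT_x$ between spin states is again in $\mathcal{S}$. Taking the element between $\Uparrow$ and $\Uparrow$, and then its trace, shows that $\langle\Omega,a\Omega\rangle=0$ on $\mathcal{S}$. Approximating $T_x^*(v\otimes{\Uparrow})$ by $\Omega\otimes\xi$ now gives
\[\langle v,av\rangle=\langle\Omega\otimes\xi,T_x^*aT_x\,\Omega\otimes\xi\rangle+o(1)=o(1).\]
Thus $\mathcal{S}=\{0\}$, which implies (b).

Let $\mathcal{K}_n$ send a traceless $a$ to $T^{-1}aT-\tr_V(T^{-1}aT)$, where $T$ has $n$ factors. As $\mathcal{S}=\{0\}$ and $V$ is finite-dimensional, some $\mathcal{K}_n$ is a strict contraction for the $L^2$ norms. This is an open condition on $L$, and $\mathcal{K}_{n+m}=(\mathcal{K}_m\otimes\mathrm{id})\mathcal{K}_n$. Parts (a) and (c) follow.
\end{proof}

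We extend $\iota_x$ by the identity on $\mathcal{M}_{>x}$. It is then a trace-preserving $*$-homomorphism on $\End V\otimes\mathcal{M}_{>x}$, and $\iota_x(a)=\iota_{x-1}(L_x^{-1}aL_x)$. A \emph{vertex} is an operator $a$ on $V\otimes\C^2\otimes\C^2$ that commutes with the sum of the load and the two spins. Placing it on sites $x,x+1$ and applying $\iota_{x-1}$ gives an operator $a(x)$, and we put $a(x,t):=\tau_t(a(x))$.

\subsection{Effective distances}

By \eqref{suth}, the two expressions
\[M_x:=ih_x-iL_xh_xL_x^{-1}-\beta L_x'L_x^{-1}=ih_x-iL_{x+1}^{-1}h_xL_{x+1}-\beta L_{x+1}^{-1}L_{x+1}'\]
agree. Using the first for $M_x$ and the second for $M_{x-1}$, we find that $i[H,L_x]=M_xL_x-L_xM_{x-1}$. Hence there are unitaries $\Psi(\mu;x,t)$ with
\[\Psi(-N,0)=1,\qquad\Psi(x,t)=L_x(t)\Psi(x-1,t),\qquad\partial_t\Psi(x,t)=M_x(t)\Psi(x,t).\]
We have $\Psi(x,t)=\tau_t(T_x)\Psi(-N,t)$. The last factor is a translate of a fixed quasi-local operator, so it asymptotically commutes with every spin observable. For a vertex $a$ placed at $x,x+1$, Lemma \ref{forget} therefore gives
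\begin{equation}\label{limit}
\Psi(x-1,t)^{-1}\tau_t(a)\Psi(x-1,t)\to a(x,t)\qquad\text{as }N\to\infty,
\end{equation}
boundedly and in every $L^n$, $n<\infty$. We apply this to the increments of $-i\Psi^{-1}\Psi'$. The self-adjoint vertices $\se:=-iL^{-1}L'$ and $\sj:=iL^{-1}M'L$ are then seen to satisfy
\begin{equation}\label{cont}
\partial_t\se(x,t)=\sj(x-1,t)-\sj(x,t),\qquad\tr\sj=\beta\,(\tr\se)'.
\end{equation}

For the rest of this section we use the carrier of capacity $k\geq1$. We write $A\preceq B$ if $A\leq Ck^CB$, uniformly in $\mu$. The determinant of \eqref{lax} gives
\begin{equation}\label{mean}
\tr\se=1-\frac{k}{k+1}a_{k+1}(\mu).
\end{equation}
In particular, $(k+1)\tr\se=1+O(kq^r)$ and $\tr\sj=O(q^r)$.

At $q=0$, $\se(x)$ indicates that the carrier is full at a ball or empty at a hole. Up to boundary terms, its sum is then the effective distance $\phi_k$ of \cite{CS}. We denote the centred and normalized effective distance by $X=X_{k,\mu}$. It is defined by $X(0,0)=0$ and
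\begin{align*}
X(x,t)-X(x-1,t)&=(k+1)(\se(x,t)-\tr\se),\\
\partial_tX(x,t)&=-(k+1)(\sj(x,t)-\tr\sj).
\end{align*}
The displacement of the effective scale is $Z(t)=Z_{k,\mu}(t):=-X(0,t)$.

These operators do not commute, so we need a substitute for $e^{ip(x+X)}$. Put $\nu:=\mu+(k+1)p$ and $\widetilde W_p:=\Psi(\mu)^{-1}\Psi(\nu)$. By \eqref{limit}, $\widetilde W_p(x,t)\widetilde W_p(0,0)^{-1}$ converges, together with its $p$-derivative, to the solution of
\begin{equation}\label{Weq}
W_p(x,t)=w_p(x,t)W_p(x-1,t),\qquad\partial_tW_p(x,t)=\omega_p(x,t)W_p(x,t)
\end{equation}
with $W_p(0,0)=1$. The vertices here are
\[w_p:=L(\mu)^{-1}L(\nu),\qquad\omega_p:=L(\mu)^{-1}(M(\nu)-M(\mu))L(\mu).\]
They are bounded and holomorphic for $|\mathrm{Im}\,p|\leq c/k$, and $W_p$ is unitary for real $p$. With $W_p(x):=W_p(x,0)$ and $G_p(t):=W_p(0,t)$, we have $W_p(x,t)=\tau_t(W_p(x))G_p(t)$. Differentiating before taking the limit shows that, for real $p$,
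\begin{equation}\label{dG}
\partial_pG_p(t)=-i\lim_{N\to\infty}\widetilde W_p(0,t)\left(Z_{k,\nu}(t)+O(ktq^r)\right)\widetilde W_p(0,0)^{-1}.
\end{equation}

\subsection{Large capacities}

The following lemma says that the magnetization is almost conserved as a function of the effective distance. Let $\ld_x:=\iota_x(\ld)$ and $\sigma_x:=\iota_x(\sgn\ld)$, with $\sgn0=0$. Define vertices, odd under the flip, by
\[\bb_p(x):=\frac{\sigma_x(1-w_p(x)^{-1})}{2i(k+1)p},\qquad\cc_p(x):=-\frac{\sigma_x\,\omega_p(x)}{2i(k+1)p}.\]

\begin{lem}\label{cons}
In operator norm,
\begin{equation}\label{b0}
\bb_0(x)=S_x-\tfrac12(\ld_x-\ld_{x-1})+O(q^r).
\end{equation}
Moreover, with $\varepsilon_p$ holomorphic and of norm $O(q^r)$ for $|\mathrm{Im}\,p|\leq c/k$,
\begin{equation}\label{law}
\partial_t(\bb_pW_p)(x,t)=(\cc_pW_p)(x-1,t)-(\cc_pW_p)(x,t)+(\varepsilon_pW_p)(x,t).
\end{equation}
\end{lem}
\begin{proof}
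Up to the common factor $(1-q^{2r}e^{-2u})^{-1}$, the diagonal entries of \eqref{lax} are $e^uq^{r\mp y}-e^{-u}q^{r\pm y}$, and the off-diagonal entries are independent of $u$. This has two consequences, valid in a fixed strip around the real $\mu$-axis. First, $L'=O(q^r)$ where $|y|\leq3$. Second, with $\varsigma=1$ for $y\geq0$ and $\varsigma=-1$ otherwise,
\[L(\mu)=e^{i\mu\varsigma S}L(0)e^{i\mu\varsigma S}+O(q^r).\]
Hence $\se=\varsigma(S+L^{-1}SL)+O(q^r)$. Now $L^{-1}SL=S+\ld-L^{-1}\ld L$, and $L^{-1}(\sgn\ld)L=\varsigma$ unless $|y|\leq1$. This proves \eqref{b0}.

By \eqref{Weq}, and dropping $p$ and $t$ from the notation, the time derivative of $\sigma_x(W(x)-W(x-1))$ is
\begin{align*}
&\sigma_x\omega(x)W(x)-\sigma_{x-1}\omega(x-1)W(x-1)\\
&\qquad+\dot\sigma_x(1-w(x)^{-1})W(x)-(\sigma_x-\sigma_{x-1})\omega(x-1)W(x-1).
\end{align*}
By \eqref{limit}, $\dot\sigma_x$ comes from the vertex $L^{-1}[\sgn\ld,M]L$. So each coefficient on the second line is a vertex, and we decompose it according to the sum of the load and the two spins. Where this sum exceeds $2$ in modulus, $\sgn\ld$ is a scalar, and the coefficient vanishes. Elsewhere $1-w^{-1}$ and $\omega$ are $O((k+1)|p|q^r)$, by the first observation. Dividing by $2i(k+1)p$ gives \eqref{law}.
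\end{proof}

To estimate sums and products of vertices, we use the inequality of Ricard and Xu \cite{RX}. For a trace-preserving conditional expectation $\E$ and $n\geq2$, it states that
\begin{equation}\label{RX}
\|a\|_n^2\leq\|\E a\|_n^2+(n-1)\|a-\E a\|_n^2.
\end{equation}
In particular, martingale differences satisfy $\|\sum m_x\|_n^2\leq(n-1)\sum\|m_x\|_n^2$. Let $\E'_x$ be the conditional expectation onto $\iota_x(\End V\otimes\mathcal{M}_{>x})$. These algebras increase as $x$ decreases. Note that $W_p(x)$ is fixed by $\E_x$ if $x\geq0$, and by $\E_x'$ if $x\leq0$. The next lemma is Gordin's decomposition \cite{G}.

\begin{lem}\label{mart}
Let $a$ be a traceless vertex with $\|a\|_\infty\preceq1$. Then, for $m\geq0$,
\begin{equation}\label{mix}
\|\E_{x-m}a(x)\|_\infty+\|\E'_{x+m}a(x)\|_\infty\preceq e^{-cm/k^2}.
\end{equation}
We can write $a(x)=m(x)+g(x)-g(x-1)$, with $g(x)\in\iota_x(\End V\otimes\mathcal{M}_{\{x+1\}})$ and $\|g\|_\infty\preceq1$, in such a way that $\E_xm(x)=0$. There is another such decomposition with $\E'_xm(x)=0$. In particular, $\|\sum_{x=1}^\ell a(x)\|_n\preceq\sqrt\ell$.
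\end{lem}
\begin{proof}
In either direction, two conditional expectations reduce $a$ to a function of the load. Each further one applies the transition matrix of a symmetric birth-and-death chain on $k+1$ states. Its jump probabilities are half the squared moduli of the off-diagonal entries in \eqref{lax}, so they lie in $[c,1/2]$. It holds with probability at least $1/2$ at the endpoints. Its absolute spectral gap is thus at least $c/k^2$, which gives \eqref{mix}. For the decompositions, take $g(x)=-\sum_{y>x}\E_{x+1}a(y)$ and $g(x)=\sum_{y\leq x}\E'_xa(y)$, respectively.
\end{proof}

Since $X(x,t)=\tau_t(X(x,0))-Z(t)=X(x,0)-\theta_xZ(t)$, we have
\begin{equation}\label{avg}
Z(t)=\tau_t(A_\ell)-A_\ell+\frac1\ell\sum_{x=1}^\ell\theta_xZ(t),\qquad A_\ell:=\frac1\ell\sum_{x=1}^\ell X(x,0).
\end{equation}
By Lemma \ref{mart}, $\|A_\ell\|_n\preceq\sqrt\ell$, and the last term of the first formula has norm $\preceq t/\sqrt\ell$. Taking $\ell=\lceil t\rceil$ and using \eqref{dG}, we obtain
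\begin{equation}\label{Zbound}
\|Z(t)\|_n\preceq\sqrt{1+t},\qquad\|\partial_pG_p(t)\|_n\preceq\sqrt{1+t}+tq^r.
\end{equation}

\begin{lem}\label{prod}
Fix $n\geq2$. There is $s_*>0$, with $1/s_*\preceq1$, such that the following hold for $1\leq|x|\leq q^{-r}$.\\
(a) For complex $p$ with $|p|\leq s_*|x|^{-1/2}$, we have $\|e^{-ipx}W_p(x)\|_n\leq C$.\\
(b) If $z=p+is\sgn x$, with $p\in\R$ and $0\leq s\leq s_*$, then
\[\|W_z(x)\|_n\leq Ce^{-s|x|/2},\qquad\|W_z(x)-e^{izx}\|_n\preceq|z||x|^{1/2}e^{-s|x|/2}.\]
\end{lem}
\begin{proof}
We use \eqref{RX} as in \cite{HNTW}. Let $x>0$. Decompose $(k+1)(\se-\tr\se)$ with $\E_xm(x)=0$, and set $U(x):=(1-ipg(x))e^{-ipx}W_p(x)$. For complex $|p|\leq s_*$,
\[U(x)=(1+ip\,m(x)+\varepsilon)U(x-1),\qquad\|\varepsilon\|_\infty\preceq|p|^2+|p|q^r.\]
As $U(x-1)$ is fixed by $\E_x$, iterating \eqref{RX} gives
\begin{equation}\label{gauss}
\|e^{-ipx}W_p(x)\|_n\leq C\exp(Ck^C|p|^2|x|).
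\end{equation}
For $x<0$, we run the recursion leftwards with the other decomposition. This proves (a).

The norm $\|W_z(x)\|_n$ is that of a product of $|x|$ Lax operators at rapidity $\mu+(k+1)z$, or of its inverse. So we may absorb $\mathrm{Re}\,z$ into $\mu$, and the first bound in (b) follows from \eqref{gauss}. The second follows from the first if $|z|>s_*|x|^{-1/2}$, and otherwise from (a) and the Schwarz lemma.
\end{proof}

\section{Euler-scale fluctuations}\label{eulersec}

Let $d_x:=\E_x-\E_{x-1}$ and $\mathcal{H}:=d_0L^2$. The transform
\[\hat a(p):=\sum_xe^{-ipx}\theta_{-x}d_xa\]
identifies the traceless part of $L^2$ with $L^2([-\pi,\pi];\mathcal{H})$. When $\sum_x\|d_xa\|_2<\infty$, we put $[a]:=\hat a(0)$. This vector is unchanged if $a$ is translated or a constant is added. For traceless operators, $\langle[a],[b]\rangle=\sum_x\tr((\theta_xa)^*b)$. By Lemma \ref{forget}, $[a]:=[a(0)]$ is defined for every vertex of every carrier.

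Local operators form a core for the self-adjoint generator $\mathcal{L}=[H,\cdot]$. Commutation with $H$ moves the right end of a product of Pauli matrices by at most one site, and only $h_x$ can move it from $x$ to $x+1$. Hence $\mathcal{L}$ acts on $\hat a(p)$ by
\[\mathcal{L}(p)=\mathcal{L}(0)+(e^{-ip}-1)\mathcal{B}+(e^{ip}-1)\mathcal{B}^*,\]
with $\mathcal{B}$ bounded. Shifting the contour in the inverse transform gives, for $0<\kappa\leq1$,
\begin{equation}\label{cone}
\|d_x\tau_t(a)\|_2\leq e^{-\kappa(|x|-C|t|)}\sum_ye^{\kappa|y|}\|d_ya\|_2.
\end{equation}

Let $P$ be the projection onto $\ker\mathcal{L}(0)$, and $\A:=P\mathcal{L}'(0)P$. This operator is bounded and self-adjoint. For any carrier, \eqref{cont} reads $i\mathcal{L}(p)\hat\se(p)=(e^{ip}-1)\hat\sj(p)$. Setting $p=0$, and then applying $P$ and differentiating, we get
\begin{equation}\label{Aj}
P[\se]=[\se],\qquad\A[\se]=P[\sj].
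\end{equation}

We say that a family of traceless operators $O_t$ has \emph{profile} $\zeta$ if the functions $y\mapsto\theta_{-\lfloor ty\rfloor}d_{\lfloor ty\rfloor}O_t$ converge to $\zeta$ in $L^2(\R;\mathcal{H})$. Equivalently, $t^{-1}\hat O_t(\kappa/t)\1_{\{|\kappa|\leq\pi t\}}$ converges in $L^2$ to the Fourier transform $\hat\zeta(\kappa)$. In this case $\|O_t\|_2^2/t\to\|\zeta\|^2$.

\begin{lem}\label{euler}
(a) For any carrier, $\int_0^t(\sj(0,s)-\tr\sj)ds$ has profile
\[y\mapsto\left(\1_{\{y>-\A\}}-\1_{\{y>0\}}\right)[\se],\]
whose squared norm is $\langle[\se],|\A|[\se]\rangle$.\\
(b) If $O_t$ has a profile $\zeta=P\zeta$, then $\tau_{-t}(O_t)$ has the profile with Fourier transform $e^{-i\kappa\A}\hat\zeta(\kappa)$.
\end{lem}
\begin{proof}
We claim that $e^{\pm it\mathcal{L}(\kappa/t)}v\to e^{\pm i\kappa\A}v$ whenever $v=Pv$. The operator $t\mathcal{L}(\kappa/t)$ is within $O(1/t)$ of $\mathcal{G}:=t\mathcal{L}(0)+\kappa\mathcal{L}'(0)$, and
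\[e^{i\mathcal{G}}v-e^{i\kappa\A}v=i\kappa\int_0^1e^{i(1-s)\mathcal{G}}(1-P)\mathcal{L}'(0)e^{is\kappa\A}v\,ds.\]
Approximate $s\mapsto(1-P)\mathcal{L}'(0)e^{is\kappa\A}v$ uniformly by a step function with values of the form $\mathcal{L}(0)w$. Since $\mathcal{L}(0)w=t^{-1}\mathcal{G}w+O(1/t)$, each step contributes $O(1/t)$. The other sign is identical, so the claim holds, and (b) follows.

The rescaled transform of the integral in (a) is
\[\frac{e^{it\mathcal{L}(\kappa/t)}-1}{t(e^{i\kappa/t}-1)}\,\hat\se(\kappa/t).\]
It is bounded by $C/|\kappa|$, and also by $\sup\|\hat\sj\|$. By the claim it tends to $(e^{i\kappa\A}-1)[\se]/(i\kappa)$, which is the transform of the stated profile.
\end{proof}

\begin{rem}\label{wick}
Suppose $O_t$ has profile $\zeta$. Up to an error in $L^2$ that is an arbitrarily small multiple of $\sqrt t$, it equals $\sum_x\theta_xb(x/t)$ for large $t$, where $b$ is a compactly supported step function with local values. We can take $b$ to vanish near $0$, and on either half-line on which $\zeta$ vanishes. We can also preserve self-adjointness and commutation with the total magnetization. In a mixed moment of such sums, only clusters of two overlapping terms contribute at leading order. So, after division by $\sqrt t$, they obey Wick's rule in the limit. By interpolation, the same holds for any families with profiles whose $L^n$ norms are all $O(\sqrt t)$.
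\end{rem}

\section{Diffusive limit for the integrated current}\label{diffsec}

We use the carrier of capacity $k$ up to time $t_k:=e^{\eta k/30}$. For $2\leq t\leq t_k$, put $\Lambda:=\lceil t^5\rceil$, so that $q^r\leq C\Lambda^{-3}$ and $\log\Lambda\preceq1$. Define
\[\Sigma(p):=\sum_{-\Lambda<x\leq\Lambda}e^{ipx}S_x.\]
By \eqref{RX}, the integral of $\Sigma$ over an interval of length $h\leq1$ has $L^n$ norm at most $C\sqrt h$.

\subsection{Evolution of the Fourier transform}

The next result says that $\tau_t(\Sigma(p))$ is close to $\Sigma(p)G_p(t)^*$.

\begin{prop}\label{fourier}
For $2\leq t\leq t_k$, $|p|\leq1$ and $n<\infty$,
\[\Big\|\int_0^p\left(\tau_t(\Sigma(z))-\Sigma(z)G_z(t)^*\right)dz\Big\|_n\preceq|p|+p^2\sqrt t+t^{-3}.\]
\end{prop}
\begin{proof}
Let $a_z$ be operator-valued and holomorphic for $|\mathrm{Im}\,z|\leq c/k$, with norm $\preceq1$. For $|x|\leq\Lambda$ and $\langle x\rangle:=1+|x|$, we claim that
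\begin{gather}
\Big\|\int_0^p(W_z(x)-e^{izx})dz\Big\|_n\preceq\frac{|p|}{\langle x\rangle^{1/2}},\label{osc1}\\
\Big\|\int_0^pza_zW_z(x)dz\Big\|_n\preceq\frac{|p|}{\langle x\rangle},\qquad\Big\|\int_0^pa_zW_z(x)dz\Big\|_n\preceq\frac1{\langle x\rangle}.\label{osc2}
\end{gather}
If $|px|\leq1$, these follow by applying Lemma \ref{prod}(b) on the real line. Otherwise we apply it on the other three sides of the rectangle with base $[0,p]$ and height $s_*\sgn x$. The bounds \eqref{osc2} also hold with $e^{izx}$ in place of $W_z(x)$.

Let $B_z:=\sum_{-\Lambda<x\leq\Lambda}\bb_z(x)W_z(x)$. We insert \eqref{b0} into $B_z-\Sigma(z)$. In the resulting sum $\sum S_x(W_z(x)-e^{izx})$, we decompose $S_x$ by Lemma \ref{mart}, using $\E_x$ for $x>0$ and $\E_x'$ for $x\leq0$. We then sum all the differences by parts. No boundary term arises at the origin, since $W_z(0)=1$. Up to $O(\Lambda q^r)$, this writes $B_z-\Sigma(z)$ as the sum of:
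\begin{itemize}
\item $\sum_xm(x)(W_z(x)-e^{izx})$, which is a martingale on each half-line;
\item for each $x$, terms of the form $za_zW_z(x)$ and $za_ze^{izx}$;
\item boundary terms of the form $a_zW_z(\pm\Lambda)$ and $a_ze^{\pm iz\Lambda}$.
\end{itemize}
By \eqref{RX}, \eqref{osc1} and \eqref{osc2}, it follows that
\begin{equation}\label{static}
\Big\|\int_0^p(B_z-\Sigma(z))dz\Big\|_n\preceq|p|+\Lambda^{-1}.
\end{equation}

Summing \eqref{law} over $x$ and integrating in time gives
\[\tau_t(B_z)-B_zG_z(t)^*=\sum_\pm\mp\int_0^t\tau_s\big((\cc_zW_z)(\pm\Lambda)\big)G_z(s)G_z(t)^*ds+O(t\Lambda q^r).\]
By \eqref{Zbound}, integration by parts and H\"older's inequality, a right factor $G_z(t)^*$ or $G_z(s)G_z(t)^*$ multiplies the bounds in \eqref{osc2} and \eqref{static} by a factor $\preceq1+|p|\sqrt t$. So the integral of the right-hand side over $[0,p]$ has norm $\preceq t^{3/2}/\Lambda$. We conclude by using \eqref{static} to replace $B_z$ by $\Sigma(z)$ in both terms on the left.
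\end{proof}

\subsection{Comparison of capacities}

Two large carriers describe the motion of the same profile. Since the profile is rough, their displacements must nearly agree.

\begin{prop}\label{compare}
For all $k\geq1$, $\mu,\mu'\in\R$, $t\geq t_k$ and $n<\infty$,
\[\|Z_{k,\mu}(t)-Z_{k+1,\mu'}(t)\|_n\leq Ce^{-ck}\sqrt t.\]
\end{prop}
\begin{proof}
Call the difference $E(t)$. By \eqref{Zbound} and interpolation, it suffices to treat large $k$, and any one value of $n\geq1$.

First let $t\in[t_k/2,t_k]$, and put $p:=t^{-3/4}$ and $\ell:=\lceil t^{7/6}\rceil$. We claim that, for either carrier,
\begin{equation}\label{taylor}
\|G_p(t)-1+ipZ(t)\|_n\preceq t^{-1/3}.
\end{equation}
Let $U:=\ell^{-1}\sum_{x=1}^\ell e^{-ipx}W_p(x)$. Lemma \ref{prod}(a) and Cauchy's estimate give $\|U-1-ipA_\ell\|_n\preceq p^2\ell$. By \eqref{Weq}, the time derivative of $\tau_t(U)G_p(t)$ has the same norm as $\ell^{-1}\sum_x\omega_p(x)e^{-ipx}W_p(x)$. Expanding $\omega_p$ to first order and applying Lemma \ref{mart}, we bound this norm by $\preceq p\ell^{-1/2}+p^2$. Finally, $\|p\,\tau_t(A_\ell)(G_p-1)\|_n\preceq p^2\sqrt{\ell t}$ by \eqref{Zbound}. Together these show that $G_p-1+ip(\tau_t(A_\ell)-A_\ell)$ has norm $\preceq t^{-1/3}$, and \eqref{avg} gives \eqref{taylor}.

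Let $h:=t^{-5/6}$ and $\Upsilon:=h^{-1/2}\int_{p-h}^p\Sigma(z)dz$. We subtract the conclusions of Proposition \ref{fourier} for the two carriers, on the interval $[p-h,p]$. Replacing $G_z$ by $G_p$ there costs $\preceq h^{3/2}\sqrt t$, by integration by parts. With \eqref{taylor}, we obtain
\[\|\Upsilon E(t)\|_1\preceq\frac{p+h^{3/2}t^{1/2}+h^{1/2}t^{-1/3}}{p\,h^{1/2}}=3t^{5/12}.\]
Now $\Upsilon$ is a sum of independent commuting spins, with coefficients bounded by $\sqrt h$, and $\|\Upsilon\|_2\geq c$. Apply the Berry--Esseen theorem to its real or imaginary part. For $\delta=t^{-1/18}$, it shows that the projection $\1_{\{|\Upsilon|\leq\delta\}}$ has trace at most $C\delta$. Hence
\[\|E(t)\|_1\preceq\delta^{-1}t^{5/12}+\sqrt{\delta t}=2t^{1/2-1/36},\]
and by interpolation $\|E(t)\|_2\leq Ce^{-ck}\sqrt t$. By \eqref{mix} and \eqref{cone} with $\kappa=c/k^2$, the sum of $\|d_xE(t)\|_2$ over $|x|>Ct$ is bounded. The Cauchy--Schwarz inequality then gives
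\begin{equation}\label{l1}
\sum_x\|d_xE(t)\|_2\leq Ce^{-ck}t.
\end{equation}

Any $t\geq t_k$ is an integer multiple of some $t'\in[t_k/2,t_k]$, and $E(t)$ is a sum of $t/t'$ time translates of $E(t')$. So \eqref{l1} implies that $\|\sum_{x=1}^\ell\theta_xE(t)\|_2\leq Ce^{-ck}t\sqrt\ell$ for every $\ell$. By \eqref{avg},
\[\|E(t)\|_2\preceq\sqrt\ell+e^{-ck}t/\sqrt\ell,\]
and we take $\ell=\lceil e^{-ck}t\rceil$.
\end{proof}

Let $z_k(\mu):=(k+1)[\se]$ for the carrier of capacity $k$. By Proposition \ref{compare} and Lemma \ref{euler}(a), there is $z_*\in\mathcal{H}$ with
\begin{equation}\label{zstar}
\sup_\mu\big\||\A|^{1/2}z_k(\mu)-z_*\big\|\leq Ce^{-ck}.
\end{equation}
We define $D_*:=\frac12\|z_*\|^2$, and let $k(t)=O(\log t)$ be the least $k$ with $t_k\geq t$.

\begin{proof}[Proof of Theorem \ref{frozen}]
Take $k=k(t)$. By Proposition \ref{compare},
\begin{equation}\label{tele}
\sup_\mu\|Z_{k,\mu}(t)-Z_{l,0}(t)\|_n\leq Ce^{-cl}\sqrt t,\qquad1\leq l<k.
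\end{equation}
So the operators $Z_{k,\mu}(t)$ are $O(\sqrt t)$ in every $L^n$, and are all within $o(\sqrt t)$ of $Z:=Z_{k,0}(t)$. The family $Z$ has the profile $\lim_l(\1_{\{y>-\A\}}-\1_{\{y>0\}})z_l(0)$, of squared norm $2D_*$. The profiles of $\E_0Z$ and $Z-\E_0Z$ are its restrictions to $y<0$ and $y>0$. By Lemma \ref{euler}(b), the profile of $\tau_{-t}(\E_0Z)$ is $\lim_l\1_{\{0<y<\A\}}z_l(0)$, which vanishes for $y<0$.

Remark \ref{wick} and a diagonal argument now give operators $Y^\pm=Y^\pm_t$ with the support, symmetry and moment properties in the statement, and with $\|Y^\pm\|_n=O(\sqrt t)$. They also give a local $Y'\in\mathcal{M}_{>0}$ such that, in $L^2$,
\[Z=Y^-+Y^++o(\sqrt t),\qquad Y^-=\tau_t(Y')+o(\sqrt t).\]
In \eqref{dG}, $Y^+$ commutes with $\widetilde W_p(0,0)$, and $\tau_t(Y')$ commutes with $\widetilde W_p(0,t)$ in the limit $N\to\infty$. Therefore, uniformly in real $p$,
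\[\partial_pG_p=-i(Y^-G_p+G_pY^+)+o(\sqrt t).\]
This holds in $L^2$, and hence in every $L^n$ by interpolation. As $Y^-$ and $Y^+$ commute, integration gives $G_p=e^{-ipY}+o(|p|\sqrt t)$, where $Y=Y_t$. Substituting this back, we find that, for each fixed $K'$,
\begin{equation}\label{expo}
\sup_{|p|\leq K'/\sqrt t}\left\|\partial_p(G_p^*-e^{ipY})\right\|_n=o(\sqrt t).
\end{equation}

Let $\chi$ be even and smooth, supported in $[-1,1]$ and equal to one near $0$. Let $\Theta$ be the primitive of its inverse Fourier transform with $\Theta(-\infty)=0$. With $a:=K'/\sqrt t$ and $b:=t^{-2}$, put
\[F(x):=\Theta(a(x-x_0))-\Theta(b(x-x_0))=\int\phi(p)e^{ipx}dp.\]
Here $\phi(p)=e^{-ipx_0}(\chi(p/a)-\chi(p/b))/(2\pi ip)$. It is supported in $cb\leq|p|\leq a$, and $|p\phi|+|p^2\phi'|\leq C_{K,K'}$. The function $\Theta(a(x-x_0))-\1_{\{x>x_0\}}$ has $\ell^2$ norm $O(a^{-1/2})$, and the increments of $\Theta(b(x-x_0))$ have $\ell^2$ norm $O(\sqrt b)$. Both $(S_x)$ and $(I_x)$ are martingale differences. So the continuity equation gives, in $L^n$,
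\[J(x_0,t)=\int\phi(p)\left(\tau_t(\Sigma(p))-\Sigma(p)\right)dp+O(a^{-1/2}+t\sqrt b).\]
The truncation at $\Lambda$ is harmless, because $b\Lambda\geq t^3$.

We now make three replacements, each justified by an integration by parts.
\begin{itemize}
\item By Proposition \ref{fourier}, replacing $\tau_t(\Sigma(p))$ by $\Sigma(p)G_p^*$ costs $O(\log^Ct)$.
\item By \eqref{expo}, replacing $G_p^*$ by $e^{ipY}$ costs $o(\sqrt t)\int_0^ap^{-1/2}dp=o(t^{1/4})$.
\item The terms of $\Sigma$ with $|x|>t^{3/4}$ have a primitive of norm $O(t^{-3/8})$, so dropping them costs $O(t^{1/8}\log t)$.
\end{itemize}
We are left with $\sum_{|x|\leq t^{3/4}}S_x(F(x+Y)-F(x))$. Here $Y$ commutes with the spins, and is independent of them. Conditioning on $Y$, we see that replacing $F$ by $\1_{\{\cdot>x_0\}}$ costs $O(a^{-1/2})$. Since $a^{-1/2}=t^{1/4}/\sqrt{K'}$ and $K'$ is arbitrary, the proof is complete.
\end{proof}

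\section{Effective speeds}\label{speedsec}

To compute $D_*$, we find generalized eigenvectors of $\A$. They come from carriers close to the reducible point in (F3).

\subsection{Pairs of carriers}

Let $K(\mu)$ and $L(\nu)$ be carriers on spaces $U$ and $V$. Multiplying matrices from (F2) gives an invertible $R=R(\mu-\nu)$ with $RKL=LKR$, which fixes the vector of maximal load. Both products are carriers. So, by Lemma \ref{forget}(b), these properties determine $R$, and $R$ is unitary. Superscripts will indicate the carrier in use.

\begin{lem}\label{pair}
(a) $[\se^{KL}]=[\se^K]+[\se^L]$.\\
(b) There is $g\in\End U$, depending only on $K$ and $\mu$, such that for all traceless $b\in\End V$,
\[\left\langle[\se^K],[\iota_0^L(b)]\right\rangle=\tr\left((R^{-1}gR-iR^{-1}R')\,b\right).\]
\end{lem}
\begin{proof}
Write $\iota=\iota^{KL}$. We have $\iota_x^L(b)=\iota_x(b)$ for $b\in\End V$. Since $T^LT^K=RT^KT^LR^{-1}$, we also have $\iota_x^K(a)=\iota_x(R^{-1}aR)$ for $a\in\End U$. Next, $\se^{KL}=\se^L+\tilde\se$, where $\tilde\se:=-i(KL)^{-1}K'L$. Differentiating $KL=R^{-1}LKR$ in $\mu$ gives
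\begin{equation}\label{cob}
\tilde\se(x)=\se^K(x)+\iota_{x-1}(\Phi)-\iota_x(\Phi),\qquad\Phi:=-iR^{-1}R'.
\end{equation}
This proves (a).

For $x\leq0$, we have $\E_x\iota_0(b)=\iota_x(b_x)$ for a traceless $b_x\in\End V$. Hence $\tr(\tilde\se(x)\iota_0(b))=-i\tr(K'K^{-1}b_x)=0$. By \eqref{cob}, the sum of $\tr(\se^K(x)\iota_0(b))$ over $x\leq0$ telescopes to $\tr(\Phi b)$. Define $g$ by $\iota_0^K(g)=\sum_{x>0}\E_0(\se^K(x)-\tr\se^K)$. The sum over $x>0$ is then $\tr(R^{-1}gRb)$.
\end{proof}

\subsection{A degenerating family}

Fix $k\geq1$ and let $\check R:=\mathsf{P}R_{kk}$. For imaginary $u$, uniqueness gives $\check R(u)^*=\check R(u)^{-1}=\check R(-u)$. By analytic continuation, $\check R(2s)$ is self-adjoint for real $s$. By (F2), it is positive definite for $0\leq s<\eta/2$, and its determinant has a simple zero at $s=\eta/2$. The intertwining relation says that $L^{(k)}(i\mu+s)L^{(k)}(i\mu-s)$ preserves the form $\check R(2s)$. Conjugating this product by $\check R(2s)^{1/2}$ thus produces a carrier, whose vector $[\se]$ we denote by $f(\mu,s)$.

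Put $e_k(\mu):=z_k(\mu)/(k+1)$, with $e_0=z_0=0$. We call $\varphi$ a \emph{test function} if it is $2\pi$-periodic and holomorphic in a strip around $\R$.

\begin{lem}\label{harm}
For a test function $\varphi$, the limit $f(\varphi):=\lim_{s\uparrow\eta/2}\overline{\varphi f(\cdot,s)}$ exists. It is unchanged if $\varphi$ is replaced by test functions $\varphi_s$ converging to $\varphi$ uniformly in a strip. Moreover, $f(1)=2\overline{e_k}$.
\end{lem}
\begin{proof}
For $L=L^{(k)}(u_1)L^{(k)}(u_2)$, let $\mathcal{F}(u_1,u_2):=[L^{-1}(\partial_{u_1}+\partial_{u_2})L]$, with $\iota$ defined through partial traces. This definition is invariant under similarities. By Lemma \ref{forget}(c), $\mathcal{F}$ is holomorphic near $(i\R)^2$ and near the points $(i\mu+s,i\mu-s)$, $0\leq s<\eta/2$, where it equals $f(\mu,s)$. By Lemma \ref{pair}(a), $\mathcal{F}(i\mu_1,i\mu_2)=e_k(\mu_1)+e_k(\mu_2)$. Hence $\partial_{u_1}\partial_{u_2}\mathcal{F}=0$ by analytic continuation.

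It follows that $f$ is harmonic, with $f=2e_k$ and $\partial_sf=0$ at $s=0$. Its $m$th Fourier coefficient is therefore $2\cosh(ms)$ times that of $e_k$. The latter must then be $O(e^{-|m|s})$ for every $s<\eta/2$, and all the claims follow.
\end{proof}

Let $\varpi_k:=k(k+2)/(k+1)^2$, and define
\[\xi_k(\varphi):=f(\varphi)-\varpi_k\,\overline{\varphi\,(e_{k+1}+e_{k-1})}.\]
Since $a_k(\mu)/k=\sum_{m\in\Z}2\eta/(4(\mu+\pi m)^2+k^2\eta^2)$ decreases strictly in $k$, we have $\rho_k>0$. So $v_k^{\mathrm{eff}}$ is a test function.

\begin{prop}\label{eigen}
For every test function $\varphi$ and every $l\geq k$,
\[\A\xi_k(\varphi)=\xi_k(v_k^{\mathrm{eff}}\varphi),\qquad\left\langle\overline{z_l},\xi_k(\varphi)\right\rangle=\tfrac23\varpi_k\,\overline{\varphi\rho_k}.\]
\end{prop}
\begin{proof}
Let $\epsilon^2:=\eta-2s$ be small. We can write $\check R(2s)=\Xi^*\mathrm{diag}(\epsilon^2,1,\dots,1)\Xi$, where $\Xi$ is invertible, load-preserving and analytic in $\epsilon^2$. Let $L_\epsilon$ be the carrier obtained by conjugating with $\mathrm{diag}(\epsilon,1,\dots,1)\Xi$. It is unitarily equivalent to the one above. Let $\Pi:=\mathrm{diag}(0,1,\dots,1)$, so that $\tr\Pi=\varpi_k$.

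The entries of $L_\epsilon$ are meromorphic in $\epsilon$ and bounded for real $\epsilon$, hence analytic. The off-diagonal blocks are odd in $\epsilon$, so they vanish at $\epsilon=0$. By (F3) and Lemma \ref{forget}(b), the limit $L_0$ is the direct sum of a scalar and, on the range of $\Pi$, a unitary copy of $\mathsf{U}:=L^{(k+1)}L^{(k-1)}$.

Let $\mathcal{P}_\epsilon g:=\tr_{\C^2}(L_\epsilon^{-1}gL_\epsilon)$. The fixed vectors of the contraction $\mathcal{P}_0$ commute with $L_0$, so they are spanned by $1$ and $\Pi$. Hence, for small $\epsilon$ and $\mu$ in a strip,
\begin{equation}\label{split}
\End V=\C1\oplus\C\Pi\oplus(1-\mathcal{P}_\epsilon)\{1,\Pi\}^\perp.
\end{equation}
Let $a$ be the vertex $\se$ or $\sj$ of $L_\epsilon$. Let $a_1$ be its partial trace over the second spin, and $a_0$ its partial trace over both. According to \eqref{split}, write $a_0=\mathrm{const}+\alpha_\epsilon^a\Pi+(1-\mathcal{P}_\epsilon)g$. Since $[g]=[L_\epsilon^{-1}gL_\epsilon]$, for $\epsilon>0$ and real $\mu$ we have
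\begin{equation}\label{slow}
[a]=\alpha_\epsilon^a[\Pi]+n_\epsilon^a,\qquad n_\epsilon^a:=[a-a_1]+[a_1-a_0+L_\epsilon^{-1}gL_\epsilon-\mathcal{P}_\epsilon g].
\end{equation}

Each vertex in $n_\epsilon^a$ has zero partial trace over the last spin on which it acts. So $n_\epsilon^a$ is bounded in $\mathcal{H}$. For the same reason, its product with $[b]$, for a local $b$, is a finite sum of traces that are continuous at $\epsilon=0$. There the scalar block contributes nothing. Thus $n_\epsilon^a$ converges weakly to $\varpi_k[a^{\mathsf{U}}]$.

The coefficient $\alpha_\epsilon^a$ converges, uniformly in a strip, to the difference between the normalized traces of $a$ on the two blocks. By \eqref{mean}, the trace of $\se$ on the whole of $L_0$ is $2-\frac k{k+1}(a_k+a_{k+2})$. On $\mathsf{U}$ it is $2-\frac{k-1}ka_k-\frac{k+1}{k+2}a_{k+2}$. The scalar block has weight $(k+1)^{-2}$, so $\alpha_0^\se=\rho_k$. By \eqref{cont}, $\alpha_0^\sj=\beta\rho_k'$.

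Applying $P$ to \eqref{slow}, and using \eqref{Aj}, gives
\[\A f-Pn_\epsilon^\sj=\frac{\alpha_\epsilon^\sj}{\alpha_\epsilon^\se}\left(f-Pn_\epsilon^\se\right).\]
We multiply by $\varphi$, average over $\mu$ and let $\epsilon\to0$. Since $[\se^{\mathsf{U}}]=e_{k+1}+e_{k-1}$ and $P[\sj^{\mathsf{U}}]=\A[\se^{\mathsf{U}}]$, Lemma \ref{harm} gives the first claim.

By \eqref{slow}, the second claim follows if $\langle\overline{z_l},[\Pi]\rangle\to\frac23\varpi_k$ uniformly in the rapidity of $L_\epsilon$. We apply Lemma \ref{pair}(b), with $K$ of capacity $l$, $L=L_\epsilon$ and $b=\Pi-\varpi_k$. The unitary $R$ is analytic in $\epsilon$ and commutes with $\Pi$ at $\epsilon=0$, for the same reasons as $L_\epsilon$. So the term containing $g$ tends to $\tr(gb)=0$. By uniqueness, the limit of $R$ on the range of $\Pi$ is a copy of $R_{l,k-1}R_{l,k+1}$.

By (F2), for $|\mathrm{Re}\,u|<\eta$, the average of $-\tr(R_{lk}^{-1}\partial_uR_{lk})$ over $\mathrm{Im}\,u$ is
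\[\vartheta_{lk}:=\frac{2\sum_{n\leq k\wedge l}n(k+l+1-2n)}{(k+1)(l+1)},\]
which equals $k-\frac{k(k+2)}{3(l+1)}$ when $k\leq l+1$. The average of $-i\tr(R^{-1}R'b)$ over the rapidity of $K$ therefore tends to
\[\varpi_k\left(2\vartheta_{lk}-\vartheta_{l,k+1}-\vartheta_{l,k-1}\right)=\frac{2\varpi_k}{3(l+1)}.\]
Multiplying by $l+1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{value}]
By Lemma \ref{harm},
\[(k+1)^2\xi_k(1)=2(k+1)\overline{z_k}-k\,\overline{z_{k+1}}-(k+2)\overline{z_{k-1}}.\]
This telescopes to
\[y_m:=\frac13\sum_{k=1}^m(k+1)^2\xi_k(1)=\overline{z_m}-\frac m3\left(\overline{z_{m+1}}-\overline{z_m}\right).\]
We use the second expression in the first slot of the scalar product, and the first in the second slot. For any polynomial $F$, Proposition \ref{eigen} then gives
\[\langle y_m,F(\A)y_m\rangle=\frac29\sum_{k=1}^mk(k+2)\,\overline{F(v_k^{\mathrm{eff}})\rho_k}.\]
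By uniform approximation, this also holds for $F=|\cdot|$. By \eqref{zstar}, $|\A|^{1/2}y_m\to z_*$, which proves the first equality.

For the second, note that $\sinh x/(x(\cosh x-c)^2)$ decreases in $x>0$ when $|c|\leq1$. Indeed, its logarithmic derivative is at most $\coth x-x^{-1}-2\tanh(x/2)<0$. Hence $\rho_k$ is an increasing function of $\cos2\mu$. Since $a_k(0)-a_k(\pi/2)=2/\sinh k\eta$,
\[\overline{|v_k^{\mathrm{eff}}|\rho_k}=\beta\,\overline{|\rho_k'|}=\frac{2(k+1)\sinh\eta}\pi\left(\frac1{k\sinh k\eta}-\frac1{(k+2)\sinh(k+2)\eta}\right).\]
Summing over $k$ gives \eqref{D}.
\end{proof}

\section{Heat equation and Green--Kubo descriptions}\label{gksec}

\subsection{Correlations and transfer statistics}

\begin{proof}[Proof of Theorem \ref{main}(a) and (c)]
Let $\mathsf{h}(x,t)$ be the height function, defined by $\mathsf{h}(0,t)=-J(0,t)$ and $\mathsf{h}(x,t)-\mathsf{h}(x-1,t)=S_x(t)$. Put $\mathcal{V}(x):=\|\mathsf{h}(x,t)\|_2^2$. By translation invariance,
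\[\mathcal{V}(x+1)-2\mathcal{V}(x)+\mathcal{V}(x-1)=2\mathcal{C}(x,t).\]
By Theorems \ref{frozen} and \ref{value}, $t^{-1/2}\mathcal{V}(\lfloor u\sqrt t\rfloor)\to\frac14\E|u-\mathcal{Z}|$, locally uniformly in $u$. Summing by parts twice, we see that the sum in (a) tends to $\frac18\int F''(u)\E|u-\mathcal{Z}|du=\frac14\E F(\mathcal{Z})$.

Let $J'$ be the approximation to $J(0,t)$ in Theorem \ref{frozen}. Given $Y_t$, it is a sum of $|Y_t|\wedge t^{3/4}+O(1)$ independent variables equal to $\pm1/2$. This proves the claims in (c) about $J(0,t)$. The characteristic function of $\mathcal{J}_t$ is the limit of $\tr(e^{i\lambda(Q+J(0,t))}e^{-i\lambda Q})$ as $m\to\infty$. By Duhamel's formula, replacing $J(0,t)$ by $J'$ changes it by at most $|\lambda|\,o(t^{1/4})$. For large $m$, $J'$ commutes with $Q$, so the result is $\tr e^{i\lambda J'}$.
\end{proof}

\subsection{Derivation of the Green--Kubo formula}

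Part (b) is sensitive to correlations at distances of order $t$, and needs a further estimate.

\begin{prop}\label{gk}
For real $\psi\in C_c^2(\R)$ and $\psi_x:=\psi(x/t)$,
\[t^{-2}\Big\|\sum_x\psi_xJ(x-1,t)\Big\|_2^2\to\frac D2\int\psi^2.\]
\end{prop}
\begin{proof}
Take $k=k(t)$ and $\mu=0$, and write $X_l=X_{l,0}$ and $Z_l=Z_{l,0}(t)$. Factors hidden in $\preceq$ are now powers of $\log t$. By Theorem \ref{frozen},
\begin{equation}\label{Jb}
\|J(x,s)\|_n\leq C(1+s)^{1/4}.
\end{equation}
By Lemma \ref{cons} at $p=0$, the spatial increments of
\[\int_0^s\cc_0(x,s')ds'-J(x,s)-\tfrac12(\ld_x(s)-\ld_x),\qquad0\leq s\leq t,\]
are $O(tq^r)$. This quantity is the time integral of an odd, hence traceless, vertex. Averaging over $\Lambda$ sites and using Lemma \ref{mart}, we see that its norm is $\preceq t^{-3/2}$. So we may interchange time integrals of $\cc_0$ and $J$, at the cost of the load terms.

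\emph{Step 1.} Differentiate \eqref{law} at $p=0$, and subtract $ix$ times \eqref{law}. With $\bb_1$ and $\cc_1$ now denoting $-i\partial_p\bb_p$ and $-i\partial_p\cc_p$ at $p=0$, we obtain
\[\cc_0(x-1)=-\partial_t(\bb_1+\bb_0X_k)(x)+(\cc_1+\cc_0X_k)(x-1)-(\cc_1+\cc_0X_k)(x),\]
up to an error $\preceq tq^r$ in the region of interest. We multiply by $\psi_x$, sum over $x$ and integrate over $[0,t]$. The vertices $\bb_1$, $\cc_1$ and $\ld$ are traceless, so they contribute $\preceq\sqrt t$.

We claim that the terms $\cc_0X_k$ contribute $o(t)$. Their contribution has the form $t^{-1}\int_0^t\sum_x\phi_x(\cc_0X_k)(x,s)ds$, where $\phi$ is bounded, supported in $|x|\leq Ct$, and has increments $O(1/t)$. Divide $\Z$ into blocks of length $\ell\leq t$, and let $\underline x$ be the left end of the block containing $x$. Then
\begin{equation}\label{bil}
\Big\|\sum_x\phi_x\cc_0(x,s)\left(X_k(x,s)-X_k(\underline x,s)\right)\Big\|_n\preceq\sqrt{t\ell}+t/\sqrt\ell.
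\end{equation}
Indeed, the martingale part of $\cc_0$ in Lemma \ref{mart} contributes $\preceq\sqrt{t\ell}$, and we sum the rest by parts. The block ends then contribute $\preceq t/\sqrt\ell$, and the increments of $\phi$ contribute $\preceq\sqrt\ell$. What remains is a weighted sum of the odd vertices $g(x-1)(X_k(x)-X_k(x-1))$, which has norm $\preceq\sqrt t$.

Take $\ell\approx t^{0.9}$, and freeze $X_k(\underline x,s)$ on time intervals of length $\ell'\approx t^{0.8}$. By Lemma \ref{mart} and \eqref{Zbound}, this costs $\preceq t\sqrt{\ell'/\ell}$. By \eqref{Jb}, the frozen expression has norm $\preceq t^{3/2}(\ell')^{-3/4}$. All these bounds are $o(t)$, which proves the claim.

By \eqref{b0} and the same summation by parts, replacing $\bb_0(x)$ by $S_{x+1}$ costs $\preceq\sqrt t$. We conclude that $\sum_x\psi_xJ(x-1,t)=\mathcal{I}_k+o(t)$, where
\[\mathcal{I}_l:=\sum_x\psi_x\left(S_{x+1}X_l(x,0)-S_{x+1}(t)X_l(x,t)\right).\]

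\emph{Step 2.} Let $l\leq k$ and $t^{0.9}\leq\ell\leq t$. For a block $B$ of length $\ell$ with left end $x_B$, put $S_B:=\sum_{x\in B}\psi_xS_{x+1}$. By \eqref{RX}, replacing $X_l(x,\cdot)$ by $X_l(\underline x,\cdot)$ in $\mathcal{I}_l$ costs at most $Cl^C\sqrt{t\ell}$. By \eqref{Jb}, $\|S_B(t)-S_B\|_n\leq Ct^{1/4}$, so replacing $S_B(t)$ by $S_B$ costs at most $Cl^Ct^{7/4}/\ell$. Hence
\begin{equation}\label{blocks}
\Big\|\mathcal{I}_l-\sum_BS_B\,\theta_{x_B}Z_l\Big\|_2\leq Cl^C\sqrt{t\ell}.
\end{equation}
For $l<k$, Proposition \ref{compare} now gives
\[\|\mathcal{I}_{l+1}-\mathcal{I}_l\|_2\leq Ce^{-cl}t^{3/2}\ell^{-1/2}+Cl^C\sqrt{t\ell}.\]
We choose $\ell\approx e^{-c'l}t$, with $c'\leq c$ so small that $\ell\geq t^{0.9}$ for all $l<k$. Summing, we find that $\|\mathcal{I}_k-\mathcal{I}_l\|_2\leq Ce^{-c''l}t$.

\emph{Step 3.} Fix $l$, and take $\ell=\lceil\delta t\rceil$. The finitely many families $S_B$ and $\theta_{x_B}Z_l$ have profiles, so Remark \ref{wick} applies to them. The $S_B$ are mutually orthogonal. They are also orthogonal to the $\theta_{x_B}Z_l$, which are even under the flip. Wick's rule therefore gives
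\[t^{-2}\Big\|\sum_BS_B\,\theta_{x_B}Z_l\Big\|_2^2\to\frac14\left\langle z_l(0),|\A|z_l(0)\right\rangle\int\psi^2.\]
We let $\delta\to0$ in \eqref{blocks}, and then $l\to\infty$. The result follows from \eqref{zstar} and Theorem \ref{value}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $\Gamma_t(x):=\tr(J(x,t)J(0,t))$. Polarizing Proposition \ref{gk} gives
\[t^{-2}\sum_{x,y}\psi(x/t)\tilde\psi(y/t)\Gamma_t(x-y)\to\frac D2\int\psi\tilde\psi.\]
By \eqref{cone}, there is $C_0$ such that $\sum_{|x|>C_0t}|\Gamma_t(x)|\to0$. Choose $\psi$ with integral one, and $\tilde\psi$ equal to one within distance $C_0$ of the support of $\psi$. We obtain $t^{-1}\sum_x\Gamma_t(x)\to D/2$. Since
\[\sum_x\Gamma_t(x)=2\int_0^t(t-s)\sum_x\tr\left(I_x(s)I_0\right)ds,\]
this is the required limit.
\end{proof}

\end{document}
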